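\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{main}{Main Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{herman}{Herman's theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{transport}[thm]{The Transport Lemma}
\newtheorem{absorption}[thm]{The Absorption Lemma}
\newtheorem{extension}[thm]{The Extension Lemma}
\newtheorem{qs}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The space of $C^\infty$ actions of a higher-genus surface group on the interval is path-connected}
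\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We prove that every $C^\infty$ action on the closed interval of the fundamental group of a closed orientable surface of genus at least two can be deformed to the trivial action through $C^\infty$ actions. The deformation can be kept small if the action is close to the trivial one. We deduce that smooth actions of these groups on the circle with a finite orbit can be deformed to the trivial action as well.

\medskip

\noindent{\bf MSC 2020:} 37C85, 37E05, 37E10, 57R30, 57S25.

\section*{Introduction}

In a codimension-one foliation of a $3$-manifold, a foliated band $\Sigma\times[0,1]$ between two compact leaves is encoded by an action of $\pi_1(\Sigma)$ on the interval. The study of deformations of foliations therefore leads to a basic question: can such an action be deformed to the trivial one, without losing regularity along the way? (See \cite{Ey09,BE,Ey16}.) Moving the generators is easy, since the group of diffeomorphisms of the interval is convex. The whole difficulty lies in preserving the relation between them.

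So far, this question has been studied for the torus, and more generally for $\Z^d$. Here is a summary of what is known. All actions are assumed to preserve the orientation.

\begin{itemize}
\item In class $C^0$, the Alexander trick deforms any action of any group on $[0,1]$ to the trivial one. This has no differentiable counterpart: the space of $C^k$ actions of Thompson's group $F$ is disconnected for every $k\ge1$ \cite{EN}.

\item The space of $\Z^d$ actions on $[0,1]$ is path-connected in class $C^1$, by work of Navas \cite{Na}. Eynard-Bontemps and Navas \cite{EN} proved that it is path-connected in the classes $C^{1+ac}$ and $C^\omega$, and connected in class $C^2$. Bonatti and Eynard-Bontemps \cite{BE} proved that it is connected in class $C^\infty$.

\item For surfaces of higher genus, the space of smooth actions on the \emph{circle} is in general disconnected, even if the Euler number is fixed. This is due to Bowden \cite{Bo} and Mann \cite{Ma}.

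\item Higher-genus surface groups have rich smooth actions on the interval. For instance, Marquis and Souto \cite{MS} built faithful ones with no global fixed point in the interior. To our knowledge, no connectedness result was available for these groups in any class $C^r$ with $r\ge1$.
\end{itemize}

The positive results for $\Z^d$ rest on averaging over the group, or on the description of centralizers due to Szekeres and Kopell. Neither tool exists for a non-amenable group, and it is suggested in \cite{EN} that connectedness is mostly a feature of small groups and of free ones. In this work, we settle the question for all higher genera, for paths and in class $C^\infty$. Throughout, $\Gamma$ denotes the fundamental group of a closed orientable surface $\Sigma$ of genus $g\ge2$.

\begin{main}\label{t:A}
The space of $C^\infty$ actions of $\Gamma$ on $[0,1]$ is path-connected. Moreover, an action that is infinitely tangent to the identity at an endpoint can be joined to the trivial one through actions with the same property.
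\end{main}

In geometric terms, every smooth foliation of $\Sigma\times[0,1]$ that is tangent to the boundary and transverse to the factor $[0,1]$ can be deformed to the product foliation among such foliations.

Our second result is local. It is in the spirit of Rosenberg's question on the local connectedness of spaces of commuting diffeomorphisms (see \cite{BE,EN}).

\begin{main}\label{t:B}
For every neighborhood $U$ of the trivial action in the space of $C^\infty$ actions of $\Gamma$ on $[0,1]$, there is a neighborhood $V$ of it all of whose elements are joined to the trivial action by a path in $U$.
\end{main}

Finally, we obtain the following consequence for the circle.

\begin{thmC}
Every $C^\infty$ action of $\Gamma$ on the circle with a finite orbit is joined to the trivial action by a path of $C^\infty$ actions.
\end{thmC}

The starting idea is to allow the relation to fail slightly. The error can be pushed along orbits, and then be absorbed by a handle of the surface on which the action is trivial. This is explained in Section \ref{s:defect}. It says nothing at global fixed points, which no error can cross, and these may form an arbitrary closed set. To deal with them, we sweep the interval from left to right and \emph{magnify} the action at the moving front, until it looks like an action by small translations (Section \ref{s:magnify}). What lies behind the front is discarded and replaced by a standard model. This erases all actions that are close to the trivial one. We are left with finitely many intervals without interior global fixed point, which are treated by induction on the number of fixed points of a simple closed curve. The Main Theorems are proved in Section \ref{s:interval}, and Theorem C in Section \ref{s:circle}.

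Several ingredients have a history. Moving the places where a plane field fails to be integrable, and filling them by means of Herman's theorem, goes back to the work of Thurston \cite{Th}; see also \cite{Ey16}, and \cite{HRT} for the derivation of local perfectness from that theorem. Bonatti and Firmo \cite{BF} showed that compact leaves of higher genus can be destroyed by perturbations. The conjugacy that makes a germ flat is a trick of Muller and Tsuboi (see \cite{Ts}), and conjugacies by large homotheties near a fixed point are used in \cite{EM}. Our use of large Dehn twists is inspired by the bending deformations of Mann and Wolff \cite{MW}. The only deep result that we quote is Herman's theorem.

Our method needs a second handle, so it does not treat the torus. It also loses derivatives, so it says nothing in finite regularity. We leave the following two questions open.

\begin{qs}
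Is the space of $C^\infty$ actions of $\Gamma$ on $[0,1]$ contractible? Is it locally path-connected at every point?
\end{qs}

\begin{qs}
Can every $C^\infty$ action of $\Gamma$ on the circle with zero Euler number be deformed to one with a finite orbit, and hence to the trivial one?
\end{qs}

\section{Notation and terminology}\label{s:notation}

Diffeomorphisms are of class $C^\infty$ and preserve the orientation. We say that one is \emph{flat} at a point if it is infinitely tangent to the identity there. Spaces of smooth maps carry the topology of $C^\infty$ convergence on compact sets. The expression ``$C^0$-close'' refers to the uniform distance on the whole domain. When a path is said to have a property ``near $\pm\infty$'', or to be ``compactly supported'', this is understood uniformly along the path.

We write $[a,b]=aba^{-1}b^{-1}$ and present $\Gamma$ by the set of generators $S=\{a_1,b_1,\dots,a_g,b_g\}$ and the relator
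$$R=[a_1,b_1]\,c,\qquad\text{where}\quad c:=[a_2,b_2]\cdots[a_g,b_g].$$
A \emph{tuple} $\sigma$ is a choice of a diffeomorphism for each generator. We use the same letter for a word and for its value on the tuple under consideration. The pair $(a_i,b_i)$ is the $i^{th}$ \emph{handle} of the tuple, and the diffeomorphism $R=R(\sigma)$ is its \emph{defect}. Thus, an action is a tuple whose defect is the identity. For every tuple,
\begin{equation}\label{e:rel}
b_1a_1b_1^{-1}=c\,R^{-1}a_1 .
\end{equation}

The translation of $\R$ by $\alpha$ is denoted $T_\alpha$, and $T:=T_1$. A vector $\tau\in\R^S=\R^2\times\R^{2g-2}$ defines an action by translations $T_\tau$. We let $|\tau|$ be the maximum norm, and we fix
$$\omega:=\tfrac{\sqrt5-1}{2},\qquad e:=(1,\omega),\qquad \tau^*:=(e,0).$$

A \emph{profile} is a smooth map $\xi:\R\to\R^S$, constant near $-\infty$ and near $+\infty$, such that the vector fields $\xi_{a_i}\partial_y$ and $\xi_{b_i}\partial_y$ commute for each $i$. The time-$1$ maps of the fields $\xi_s\partial_y$ then define an action $\exp\xi$, whose global fixed points are the zeroes of $\xi$. The commutation holds if $\xi$ follows a polygonal line along each side of which each pair $(\xi_{a_i},\xi_{b_i})$ stays on a line through the origin. It is preserved when $\xi$ is multiplied by a function.

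Finally, we identify $[-\infty,+\infty]$ with a compact interval in such a way that $\partial_y$ extends to a smooth vector field vanishing to infinite order at both endpoints. A path of actions on $\R$ that are by translations near $\pm\infty$ then yields a path of actions on this compact interval, all flat at the endpoints.

\section{The starting idea: moving and absorbing the defect}\label{s:defect}

We begin with two elementary tools.

\begin{lem}\label{l:trunc}
Let $z'<z$, and let $f$ be a diffeomorphism of $\R$ with $|f-\id|<(z-z')/4$ on $[z',z]$. There is a diffeomorphism $\bar f$, depending continuously on $f$, which equals $\id$ on $(-\infty,z']$ and $f$ on $[z,\infty)$, and satisfies $\sup_{[z',z]}|\bar f-\id|\le 3\sup_{[z',z]}|f-\id|$.
\end{lem}

\begin{proof}
Let $\theta$ be a smooth nondecreasing function equal to $0$ up to the midpoint of $[z',z]$ and to $1$ from $z$ on. Let $\beta$ be a bump function of integral $1$ supported in the left half of $[z',z]$, with $0\le\beta\le3/(z-z')$. Set $\lambda:=\int D\theta\cdot(f-\id)$, and define $\bar f$ by $\bar f(z')=z'$ and
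$$D\bar f=(1-\theta)+\theta\, Df+\lambda\beta>0.$$
An integration by parts gives the other properties.
\end{proof}

We call $\bar f$ the \emph{truncation} of $f$ on $[z',z]$.

\begin{lem}\label{l:conj}
Let $A,A'$ be diffeomorphisms of $\R$ that coincide on $[y_0,\infty)$ and are larger than $\id$ on $(-\infty,y_0]$. There is a unique diffeomorphism $\Theta$ equal to $\id$ on $[y_0,\infty)$ such that $\Theta A\Theta^{-1}=A'$. It depends continuously on $(A,A')$. If $A=A'=T_\alpha$ near $-\infty$, then $\Theta$ commutes with $T_\alpha$ near $-\infty$.
\end{lem}

\begin{proof}
One must set $\Theta(y)=(A')^{-n}A^n(y)$ for any $n\ge 0$ such that $A^n(y)\ge y_0$, and this formula has all the stated properties.
\end{proof}

Suppose that the defect of a tuple is the identity on $[y_0,\infty)$, and that $a_1$, $A:=b_1a_1b_1^{-1}$ and $A':=c\,a_1$ are larger than $\id$ on $(-\infty,y_0]$. By \eqref{e:rel}, the lemma applies, and replacing $b_1$ by $\Theta b_1$ turns the tuple into an action. We call this operation \emph{solving for $b_1$}.

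The next lemma moves a small defect across any interval free of global fixed points. It is essential that only $C^0$ smallness is required.

\begin{transport}\label{l:transport}
Let $x_0<x_1$ and $1\le k\le g$. Let $(m_p)_{p\in\Omega}$ be a continuous family of actions on $\R$, indexed by a metrizable space, whose first $k$ handles have no common fixed point in $[x_0,x_1]$. For a tuple $\sigma$ whose defect is flat at $x_1$, let $\Delta_p(\sigma)$ be the sum of the $C^0$ distances from $R(\sigma)$ to $\id$ and from the first $2k$ generators of $\sigma$ to those of $m_p$.

There are a continuous function $\eps:\Omega\to(0,\infty)$ and a continuous map $(p,\sigma)\mapsto\sigma'$, defined for $\Delta_p(\sigma)<\eps(p)$, with the following properties:
\begin{enumerate}
\item The defect of $\sigma'$ equals $\id$ on $[x_0,x_1]$ and $R(\sigma)$ on $[x_1,\infty)$.
\item If $\sigma$ is an action, then $\sigma'=\sigma$. Moreover, $\Delta_p(\sigma')$ goes to $0$ with $\Delta_p(\sigma)$, locally uniformly in $p$.
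\item Only the first $k$ handles are modified, on a compact set that can be chosen locally independent of $p$ and independent of $\sigma$. If the generators of $m_p$ move points by at most $r$, this set lies in the $C_g r$-neighborhood of $[x_0,x_1]$, where $C_g$ depends only on $g$.
\end{enumerate}
\end{transport}

\begin{proof}
Let $R_i:=[a_1,b_1]\cdots[a_i,b_i]$, and let $\hat a_i,\hat b_i$ be the conjugates of $a_i,b_i$ by $R_{i-1}a_ib_i$. By induction on $k$, the words $\hat a_i,\hat b_i$ with $i\le k$ generate the same group as the first $k$ handles. Given a diffeomorphism $\kappa$, a direct computation shows that:
\begin{itemize}
\item replacing $a_i$ by $(R_{i-1}^{-1}\kappa R_{i-1})\,a_i$ changes the defect $R$ into $[\kappa,\hat b_i]\,R$;
\item replacing $b_i$ by $(R_{i}^{-1}\kappa R_{i})\,b_i$ changes it into $[\hat a_i,\kappa]\,R$.
\end{itemize}
Let $w$ be one of the words $\hat a_i^{\pm1},\hat b_i^{\pm1}$, and suppose that $\kappa$ is supported in an interval $J$ disjoint from $w(J)$. Using these formulas with $\kappa^{\pm1}$ or $w\kappa^{\pm1}w^{-1}$ in place of $\kappa$, we get a \emph{move} that modifies a single generator and has the effect
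\begin{equation}\label{e:move}
R\ \longmapsto\ (w\kappa w^{-1})\,\kappa^{-1}R .
\end{equation}

Fix $p$. By compactness, there are points $x_1=z_0>z_1>\dots>z_N=x_0>z_{N+1}$ such that, under $m_p$, each $J_j:=[z_{j+1},z_{j-1}]$, $1\le j\le N$, is sent entirely to its left by one of the above words $w_j$, with $i\le k$. This remains true for nearby parameters $p$, and for tuples with small $\Delta_p$.

We perform $N$ moves. Before the $j^{th}$ one, the defect $R$ is the identity on $[z_{j-1},x_1]$ and is flat at $x_1$. Let $\kappa_j$ be the truncation on $[z_{j+1},z_j]$ of the diffeomorphism equal to $R$ on $(-\infty,x_1]$ and to $\id$ on $[x_1,\infty)$. It is supported in $J_j$. After the move \eqref{e:move} associated to $w_j$ and $\kappa_j$, the defect is the identity on $[z_j,x_1]$, and it is unchanged on $[x_1,\infty)$. By Lemma \ref{l:trunc}, all the maps involved are $C^0$-small when $\Delta_p(\sigma)$ is, so the process can be carried out to the end. The generators are only modified on images of the $J_j$ under words of length bounded in terms of $g$, and the length of $J_j$ is at most the displacement of $w_j$. This proves the lemma near the parameter $p$.

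To globalize, perform each move gradually, using $(1-t)\,\id+t\kappa_j$ in place of $\kappa_j$. This gives a homotopy from $\sigma$ to $\sigma'$, parametrized by $[0,1]$, along which the defect is flat at $x_1$ and constant on $[x_1,\infty)$. If the defect is already the identity on $[x_0,x_1]$, it remains so, because then $\kappa_j=\id$ for $j<N$ and $\kappa_N$ is supported in $(-\infty,x_0]$.

Now cover $\Omega$ by a locally finite, totally ordered family of open sets on which such homotopies are available. Choose continuous functions $\theta_\alpha:\Omega\to[0,1]$ supported in these sets, with $\max_\alpha\theta_\alpha=1$. Apply the homotopies in order, the one of index $\alpha$ being stopped at time $\theta_\alpha(p)$. Locally, only finitely many of them act, and each keeps $\Delta_p$ small. Their composition is therefore defined when $\Delta_p(\sigma)$ is less than some positive continuous function of $p$, and it has the required properties.
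\end{proof}

When we solve for $b_1$, the defect does not really disappear. It leaves a trace near $-\infty$, where $b_1$ becomes a periodic diffeomorphism instead of a translation. By Kopell's lemma, such an action does not in general extend smoothly to $-\infty$. We get rid of this trace using a second handle and the following result. (See \cite[Chapitre IX]{He} for the existence. The continuity follows from the local conjugacy theorem in the Annexe of \cite{He}.)

\begin{herman}
Every diffeomorphism $f$ of $\R$ commuting with $T$ and with translation number $\omega$ equals $\phi\, T_\omega\,\phi^{-1}$ for a unique diffeomorphism $\phi$ commuting with $T$ and fixing $0$. The map $f\mapsto\phi$ is continuous.
\end{herman}

\begin{absorption}\label{l:absorb}
Given $N>0$, there are $L>0$ and a continuous map that associates an action $\cA(h)$ on $\R$ to each diffeomorphism $h$ commuting with $T$ with $|h-T_\omega|<N$, in such a way that:
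\begin{enumerate}
\item $\cA(h)$ equals $(T,h,\id,\dots,\id)$ on $[0,\infty)$ and $T_{\tau^*}$ on $(-\infty,-L]$;
\item the generator $a_1$ has no fixed point, and $\cA(T_\omega)=T_{\tau^*}$.
\end{enumerate}
\end{absorption}

\begin{proof}
There are compactly supported vector fields $X,Y$ such that $\sum_{j\in\Z}[X,Y](y+j)$ never vanishes. Indeed, take $Y(y)=Y_0(y/l)$ for a nonnegative bump function $Y_0$, and $X=y\,\partial_y$ near the support of $Y$. Up to sign, the sum divided by $l$ is a Riemann sum for $\int(y\,DY_0-Y_0)=-2\int Y_0$, so it has no zero if $l$ is large.

Apply Lemma \ref{l:conj} to $A=T$ and $A'=[\exp uX,\exp tY]\circ T$. Near $-\infty$, the conjugacy coincides with a diffeomorphism commuting with $T$, which depends smoothly on $(u,t)$ and is the identity if $ut=0$. It thus has the form $y\mapsto y+ut\,G(u,t,y)$, and a first-order computation gives $G(0,0,y)=\pm\sum_j[X,Y](y+j)$. Changing $X$ to $-X$ if necessary, we assume that this is positive. Let $F_t$ be the periodic diffeomorphism obtained for $u=|t|$. Then $F_0=\id$, and $t\mapsto F_t(y)$ is strictly increasing on some interval $[-t_0,t_0]$ independent of $y$.

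Choose $n$ such that $F_{t_0}^n>T_N$ and $F_{-t_0}^n<T_{-N}$. Let the second handle consist of $n$ copies of $(\exp|t|X,\exp tY)$, translated by integers, far apart from each other and far to the left of $0$. Let the further handles be trivial, set $(a_1,b_1):=(T,h)$, and solve for $b_1$. We get an action which equals $(T,F_t^nh,\id,\dots,\id)$ on a left half-line. The translation number is strictly monotone at irrational values. Hence, there is a unique $t\in(-t_0,t_0)$ for which that of $F_t^nh$ is $\omega$, and it depends continuously on $h$.

For this value of $t$, write $F^n_th=\phi\,T_\omega\,\phi^{-1}$ as in Herman's theorem. Since $|\phi-\id|<1$, we may consider the truncation $\bar\phi$ of $\phi$ on a fixed interval of length $5$ lying far inside that half-line. The map $\phi^{-1}\bar\phi$ equals $\phi^{-1}$ to the left of this interval and $\id$ to its right. We let $\cA(h)$ be the conjugate of our action by this map. If $h=T_\omega$, then $t=0$ and $\phi=\id$.
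\end{proof}

If an action equals $(T_\alpha,h,\id,\dots,\id)$ on a left half-line, we can \emph{absorb} $h$: we replace the action, far inside this half-line, by the one provided by the lemma in a suitable affine coordinate. The new action equals $T_{\alpha\tau^*}$ near $-\infty$.

\section{Magnifying an action near a point}\label{s:magnify}

We want to conjugate by maps with an arbitrarily large derivative at a point, while keeping control of all the derivatives of the conjugates. The trick is to write diffeomorphisms as variable-time flow maps of a single vector field.

Fix a smooth function $W$ on $[0,\infty)$ which equals $y$ on $[0,1]\cup[5/2,\infty)$, vanishes to infinite order at $2$, and is positive outside $\{0,2\}$. Fix also a bump function $\beta\ge0$ supported in $(1,5/2)$, with $\beta(2)>0$. For $\delta\in[0,1]$, let $\Phi^t_\delta$ be the flow of $W_\delta\,\partial_y$, where $W_\delta:=W+\delta\beta$. For $\delta>0$, set
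$$\chi_\delta(y):=\exp\int_3^y\frac{dt}{W_\delta(t)},\qquad d(\delta):=\chi_\delta(1),\qquad \nu_\delta:=\frac{d(\delta)}{\chi_\delta}.$$
Then $\chi_\delta$ is a diffeomorphism of $[0,\infty)$ satisfying $\chi_\delta\circ\Phi_\delta^t=e^t\chi_\delta$. It equals $d(\delta)\,y$ on $[0,1]$ and $y/3$ on $[5/2,\infty)$. The function $d$ is increasing and goes to $0$ with $\delta$.

\begin{lem}\label{l:chi}
As $\delta\to0$, the functions $\chi_\delta$ and $\nu_\delta$ converge in the $C^\infty$ topology, on $[0,\infty)$ and $(0,\infty)$ respectively. The limit $\chi_0$ vanishes on $[0,2]$ and is a diffeomorphism from $(2,\infty)$ to $(0,\infty)$. The limit $\nu_0$ vanishes on $[2,\infty)$, and $1/\nu_0$ is a diffeomorphism from $(0,2)$ to $(0,\infty)$. Both diffeomorphisms conjugate $\Phi_0^t$ to the multiplication by $e^t$.
\end{lem}

\begin{proof}
The pointwise convergence and the description of the limits follow from the definitions. It remains to bound the derivatives near $2$. The $k^{th}$ derivative of $\chi_\delta$ is the product of $\chi_\delta/W_\delta^k$ with a polynomial in $W_\delta$ and its derivatives, and similarly for $\nu_\delta$. On a small interval around $2$, and for small $\delta$, we have $k\,|DW_\delta|\le1$. On this interval, $\chi_\delta/W_\delta^k$ is nondecreasing and $\nu_\delta/W_\delta^k$ is nonincreasing. They are thus bounded by their values at the endpoints, uniformly in $\delta$.
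\end{proof}

Given a diffeomorphism $f$ of $[0,\infty)$, numbers $x\ge0$, $\delta\in[0,1]$ and $\tau\in\R$, define
\begin{equation}\label{e:M}
M[f;x,\delta,\tau](y):=\Phi_\delta^{u(y)}(y),\qquad
u(y):=\log\Big(\int_0^1Df\big(x+t\chi_\delta(y)\big)\,dt+\tau\,\nu_\delta(y)\Big).
\end{equation}
This makes sense on $[1/2,\infty)$ if $2|\tau|<\inf Df$, and on $[0,\infty)$ if $\tau=0$. By Lemma \ref{l:chi}, \emph{it depends continuously on $(f,x,\delta,\tau)$, including at $\delta=0$.} We shall use two properties.

\begin{itemize}
\item If $\delta>0$ and $f(x)-x=d(\delta)\,\tau$, then $\chi_\delta\circ M=f(x+\chi_\delta)-x$. In other words, $M$ is the expression of $f$ in the coordinate $y\mapsto x+\chi_\delta(y)$.
\item If $\delta=0$ and $f(x)=x$, then $M$ is flat at $2$. On $(2,\infty)$, it is the expression of $f$ in the coordinate $x+\chi_0$. To the left of $2$, it is conjugated by $1/\nu_0$ to the affine map $z\mapsto Df(x)\,z+\tau$.
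\end{itemize}

As a first application, we can separate the pieces of an action along finitely many global fixed points.

\begin{lem}\label{l:flat}
There is a continuous homomorphism $f\mapsto f^\flat$ from $\Diff^\infty_+([0,1])$ to itself such that $f^\flat$ is supported in $[1/3,2/3]$, where it is conjugated to $f$ by a fixed homeomorphism. It has the following property.

Let $G$ be the group of diffeomorphisms of $[0,n]$, or of $\R/n\Z$, that preserve the set of integer points. The identity of $G$ is homotopic, through continuous homomorphisms, to the endomorphism that applies $\flat$ to each of the induced maps between unit intervals. This homotopy preserves flatness at integer points.
\end{lem}

\begin{proof}
For $\delta>0$, let $\Xi_\delta$ be the odd diffeomorphism of $\R$ that commutes with $T$ and equals $\frac12\chi_\delta(6y)$ on $[0,1/2]$. Let $\Xi_0$ be its limit as $\delta\to0$. We first conjugate along an isotopy from $\id$ to $\Xi_1$ fixing the integers. We then consider $\Xi_\delta^{-1}f\,\Xi_\delta$, and we claim that this extends continuously to $\delta=0$.

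On the open middle thirds of the unit intervals, this is clear, since $\Xi_0$ maps each of them diffeomorphically onto the corresponding open unit interval. Near $[j-\frac13,j+\frac13]$, for an integer $j$, the conjugate is given in affine coordinates by \eqref{e:M} with $\tau=0$, where $W_\delta$ and $\chi_\delta$ are extended as odd functions. The claim follows.

In these coordinates, the limit is the flow map $\Phi_0^{\log Df(j)}$ on $[j-\frac13,j+\frac13]$, and it is flat at the endpoints of this interval. Multiplying all these times by a factor that decreases from $1$ to $0$ completes the homotopy. The map $f^\flat$ is $\Xi_0^{-1}f\,\Xi_0$ on $[1/3,2/3]$, extended by the identity.
\end{proof}

\section{Path-connectedness of smooth actions on the interval}\label{s:interval}

\subsection{General idea and discussion}

Say that an action on an interval $[p,q]$ has a \emph{straight end} at $p$ if, near this point, the generators are flow maps, not all trivial, of a smooth vector field having an isolated zero of infinite order at $p$. The Main Theorems rest on the next three statements.

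\begin{prop}\label{p:small}
For every neighborhood $U$ of the trivial action on $[0,1]$, there is a neighborhood $V$ such that every action in $V$ supported in $[1/3,2/3]$ is joined to the trivial one by a path in $U$ made of actions that are flat at both endpoints.
\end{prop}

\begin{prop}\label{p:end}
Let $\rho$ be an action on $[0,1]$, flat at $1$, whose set of global fixed points is $[0,p]\cup[q,1]$, with $0<p<q\le1$. Then $\rho$ is joined, through actions that are flat at both endpoints, to an action $\rho'$ with a straight end at $0$ whose set of global fixed points is $\{0\}\cup[q',1]$, with $0<q'<1$. Moreover, the left germ of $\rho'$ at $q'$ is smoothly conjugated to that of $\rho$ at $q$.
\end{prop}

\begin{prop}\label{p:line}
Let $\rho$ be an action on $\R$ that has no global fixed point and is by translations near $\pm\infty$. Then $\rho$ is joined to the trivial action by a path of actions that are by translations near $\pm\infty$.
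\end{prop}

Let us first explain how they imply our results.

\begin{proof}[Proof of the Main Theorem \ref{t:B}]
The homotopy of Lemma \ref{l:flat}, with $n=1$, fixes the trivial action. If $\rho$ is close enough to the trivial action, this homotopy therefore joins $\rho$ to $\rho^\flat$ inside $U$, and Proposition \ref{p:small} applies to $\rho^\flat$.
\end{proof}

\begin{proof}[Proof of the Main Theorem \ref{t:A}]
Call an action \emph{trivializable} if it is joined to the trivial one through actions that are flat at both endpoints. This property is invariant under smooth conjugacy.

Let $\rho$ be an action on $[0,1]$, and let $Z$ be its set of global fixed points. For $p<q$ in $Z$, let $\rho_{[p,q]}$ be the restriction of $\rho$ to $[p,q]$, rescaled affinely to $[0,1]$. The rescaling multiplies $j^{th}$ derivatives by $(q-p)^{j-1}$, and the first derivative of each generator takes the value $1$ on $[p,q]$. By Proposition \ref{p:small}, there is thus $\ell>0$ such that $\rho_{[p,q]}^\flat$ is trivializable whenever $q-p\le\ell$.

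We claim that it is also trivializable whenever $(p,q)\cap Z=\emptyset$. Indeed, apply Proposition \ref{p:end} to it, then reverse the orientation of the interval and apply this proposition again. We reach an action whose support is an interval with two straight ends and no global fixed point inside. Identify the interior of this interval with $\R$ so that the two vector fields become constant near $\pm\infty$. Proposition \ref{p:line} then provides the rest of the path.

Now choose points $0=p_0<\dots<p_n=1$ of $Z$ such that each $[p_j,p_{j+1}]$ is of one of these two types. Conjugate $\rho$ to an action on $[0,n]$ by a diffeomorphism sending $p_j$ to $j$. By Lemma \ref{l:flat}, this action is joined to one whose restriction to $[j,j+1]$ is smoothly conjugated to $\rho^\flat_{[p_j,p_{j+1}]}$; here we use that $\flat$ is a homomorphism. Each of these restrictions is trivializable, and the corresponding paths fit together smoothly. Flatness at an endpoint is preserved at every stage.
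\end{proof}

Propositions \ref{p:small} and \ref{p:end} are proved in Section \ref{ss:sweep}, after some preparation in Section \ref{ss:ext}. Proposition \ref{p:line} is proved in Section \ref{ss:line}.

\subsection{Extension of local actions close to translations}\label{ss:ext}

We need a compact family of models that turn an arbitrary action by translations into the one for which we can absorb. Write $\tau=(\tau_1,\tau')\in\R^2\times\R^{2g-2}$. Let $\cP$ be the compact set of triples $(\tau,\theta,\zeta)\in\R^S\times[0,1]\times\R^{2g-2}$ such that $|\tau|=1$ and $\frac12\le|\zeta|\le1$, and
$$\big(\theta=0\ \text{ or }\ \zeta=\tau'\big)\quad\text{and}\quad\big(\theta=1\ \text{ or }\ |\tau_1|\ge\tfrac12\big).$$
We identify such a triple with the profile $\xi$ that, as $y$ decreases from $0$ to $-1$, follows the polygonal line
$$(\tau_1,\tau')\to(\tau_1,\theta\tau')\to(\tau_1,\zeta)\to(0,\zeta)\to(e,\zeta)\to(e,0)$$
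with a fixed smooth parametrization of the sides. It equals $\xi^+:=\tau$ on $[0,\infty)$ and $\tau^*$ on $(-\infty,-1]$. The first of the two displayed conditions ensures that $\xi$ is a profile, and the second one that it never vanishes.

\begin{lem}\label{l:lift}
Every path in the sphere $\{|\tau|=1\}$, parametrized by an open interval, lifts to $\cP$ under $\xi\mapsto\xi^+$ after a weakly monotone reparametrization. The lift can be chosen to converge at each end at which the path converges.
\end{lem}

\begin{proof}
The sphere is covered by the open sets $\{|\tau_1|>\frac12\}$ and $\{|\tau'|>\frac12\}$. Over these, we have the sections $(\theta,\zeta)=(0,\zeta_0)$, for a fixed $\zeta_0$, and $(\theta,\zeta)=(1,\tau')$. Over a point of the intersection, they are joined in the fiber: move $\zeta$ from $\zeta_0$ to $\tau'$ in the connected shell $\{\frac12\le|\zeta|\le1\}$, and then $\theta$ from $0$ to $1$. Cut the path into a locally finite family of arcs, each contained in one of the two open sets, with a single arc near each end at which it converges. Use the sections along the arcs, and pause at the junctions.
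\end{proof}

A \emph{local action} is a family $\mu=(\mu_s)_{s\in S}$ of smooth increasing embeddings of $[0,1]$ into $\R$ for which the relator is defined and equal to the identity on $[1/4,3/4]$.

\begin{extension}\label{l:ext}
There are $r_0>0$, a positive continuous function $\eps$ on $(0,r_0]\times\cP$, and a continuous map $(r,\xi,\mu)\mapsto E(r,\xi,\mu)$, defined for local actions $\mu$ with $\|\mu-T_{r\xi^+}\|_{C^1}<\eps(r,\xi)$ and taking values in tuples on $\R$, such that:
\begin{enumerate}
\item $E$ equals $\mu$ on $[0.6,0.7]$ and $T_{r\tau^*}$ on $(-\infty,-4]$;
\item its defect is the identity on $(-\infty,0.65]$, and it has no global fixed point;
\item $E(r,\xi,T_{r\xi^+})=\exp(r\xi)$.
\end{enumerate}
\end{extension}

\begin{proof}
We take $r_0$ very small compared to $1/g$, to $1/C_g$, and to $1/L$, where $L$ is given by the Absorption Lemma for $N=1$. We shrink $\eps$ whenever needed.

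Let $m:=\exp(r\xi)$, and let $\beta$ be a bump function supported in $(1/4,3/4)$ and equal to $1$ on $[0.4,0.7]$. Then $\sigma:=m+\beta\,(\mu-m)$ is a tuple that is $C^0$-close to $m$, and its defect is the identity on $[0.45,0.65]$. Apply the Transport Lemma to the family of all $m$, with $k=g$ and $[x_0,x_1]=[-2,1/2]$. The new tuple is $C^0$-close to $m$. It equals $\mu$ on $[0.6,0.7]$ and $T_{r\tau^*}$ on $(-\infty,-2.1]$, and its defect is the identity on $[-2,0.65]$.

Next, solve for $b_1$ with $y_0=-2$. (The defect to the right of $0.65$ plays no role: in Lemma \ref{l:conj}, replace $A'$ by $A$ on $[0,\infty)$.) Both $A$ and $A'$ are $C^0$-close to $T_r$ on $(-\infty,-2]$, and equal to it on $(-\infty,-2.2]$, so $\Theta$ is $C^0$-close to the identity. On $(-\infty,-2.5]$, the resulting tuple is $(T_r,h,\id,\dots,\id)$, where $h$ commutes with $T_r$ and $|h-T_{r\omega}|<r$. Finally, absorb $h$ using the coordinate $y\mapsto ry-3$.

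No global fixed point appears, since the result is $C^0$-close to $m$ on $[-3,\infty)$, and $a_1$ has no fixed point in $(-\infty,-3]$. If $\mu=T_{r\xi^+}$, then $\sigma=m$ and none of the three operations modifies it.
\end{proof}

\subsection{Deformation of actions close to the trivial one}\label{ss:sweep}

Let $\rho$ be an action on $[0,1]$ that is trivial near $0$ and flat at $1$. We extend it by the identity to $[0,\infty)$, and we let $Z$ be its set of global fixed points in $[0,1]$. We are going to build actions on the compact interval $I:=[-\infty,3]$, all of them flat at both endpoints.

For $p\in Z$, let $\rho_p$ be the action on $I$ that is trivial on $[-\infty,2]$ and in which each $s\in S$ acts by $M[s;p,0,0]$ on $[2,3]$. The map $p\mapsto\rho_p$ is continuous, and $\rho_1$ is trivial. Moreover, $\rho_0$ is conjugated to $\rho$ by any diffeomorphism $I\to[0,1]$ whose inverse agrees with $\chi_0^{-1}$ on a neighborhood of the support of $\rho$. Our task is to interpolate between the $\rho_p$ across the gaps of $Z$.

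\medskip
\noindent\underline{Step 1: choice of the magnification.} For $x\in[0,1]$, set
$$v(x):=\big(s(x)-x\big)_{s\in S},\qquad \eta(x):=|v(x)|+\max_{s\in S}|Ds(x)-1|.$$
Given $x\notin Z$ and a small $r>0$, let $d:=|v(x)|/r$ and $\tau:=v(x)/|v(x)|$. Consider the magnified maps
$$\mu_s(y):=\frac{s(x+dy)-x}{d},\qquad y\in[0,1].$$
We have $\mu_s(0)=r\tau_s$ and $D^j\mu_s(y)=d^{\,j-1}D^js(x+dy)$. Since $d\le\eta(x)/r$, it follows that, for $k\ge2$ and $d\le1$,
\begin{equation}\label{e:window}
\|\mu-T_{r\tau}\|_{C^k}\le K_k\,\eta(x)/r,
\end{equation}
where $K_k\ge1$ depends only on a bound for the $C^k$ norms of the generators.

By compactness of $\cP$ and continuity of $E$, for each large $n$ there are $k_n\ge2$ and $\eps_n>0$, independent of $\rho$, with the following property. If $r\in[2^{-n-1},2^{-n}]$, $\xi\in\cP$ and $\|\mu-T_{r\xi^+}\|_{C^{k_n}}\le\eps_n$, then $E(r,\xi,\mu)$ is defined and is $2^{-n}$-close to $\exp(r\xi)$ in $C^n([-5,1])$.

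Fix a large $n_0$, such that in particular $2^{2-n_0}\le\min_s\inf Ds$. Choose a strictly decreasing sequence $(\eta_n)_{n\ge n_0}$ of positive numbers such that
$$2^{n+1}K_{k_n}\eta_n\le\eps_n\qquad\text{and}\qquad 2^{n+1}\eta_n\le2^{-n}d(1).$$
Let $r(\cdot)$ be an increasing homeomorphism from $(0,\eta_{n_0}]$ to $(0,2^{-n_0}]$ with $r(\eta_n)=2^{-n}$. We say that $x$ is \emph{admissible} if $\eta(x)\le\eta_{n_0}$, and for such an $x\notin Z$ we take $r:=r(\eta(x))$ above.

Then $d=d(\delta)$ for a unique $\delta\in(0,1]$. For any $\xi\in\cP$ with $\xi^+=\tau$, we define an action $\rho_{x,\xi}$ on $I$ by letting $s\in S$ act as
$$E(r,\xi,\mu)_s\ \text{ on }(-\infty,0.7]\qquad\text{and}\qquad M[s;x,\delta,r\tau_s]\ \text{ on }[0.6,3].$$
Both expressions equal $\mu_s$ on $[0.6,0.7]$. The relation holds on $(-\infty,0.65]$ by the Extension Lemma, and on $[0.65,3]$ because $M$ is the expression of $\rho$ in another coordinate. The action $\rho_{x,\xi}$ depends continuously on $(x,\xi)$. Our choices ensure that:
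\begin{equation}\label{e:small}
\text{as }\eta(x)\to0,\text{ we have } r\to0,\ \delta\to0\text{ and }E(r,\xi,\mu)\to\id\text{ on }[-5,1],
\end{equation}
the last convergence being in the $C^\infty$ topology and uniform in $\xi$.

\medskip
\noindent\underline{Step 2: crossing a gap.} Let $(p,q)$ be a component of $[0,1]\setminus Z$ whose closure consists of admissible points. Lifting $x\mapsto v(x)/|v(x)|$ by Lemma \ref{l:lift}, we get a path of actions $\rho_{x,\xi}$ parametrized by an open interval. We complete it to a path from $\rho_p$ to $\rho_q$. We deal with the end $p$, the other one being analogous. Let $\lambda:=(Ds(p))_{s\in S}$ and $\mathbf 1:=(1,\dots,1)$.

If $\lambda=\mathbf 1$, then $\eta(x)\to0$ as $x\to p$. In this case, $M[s;p,0,0]$ is the identity on $[0,2]$. Hence, $\rho_{x,\xi}$ converges to $\rho_p$ by \eqref{e:small}, whatever the behavior of $\xi$.

If $\lambda\ne\mathbf 1$, then $v(x)/|v(x)|$ converges to a vector $\tau$ proportional to $\lambda-\mathbf 1$, so we may assume that $\xi$ converges. Moreover, $r$ converges to $r(\eta(p))$ and $\delta$ to $0$. Hence, $\rho_{x,\xi}$ converges to an action that equals $\rho_p$ on $[2,3]$. On $[-\infty,2]$, it is given by
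\begin{equation}\label{e:affine}
E\big(r,\xi,(y\mapsto\lambda_sy+r\tau_s)_{s\in S}\big)\ \text{ on }(-\infty,0.7],\qquad
y\mapsto\Phi_0^{\log(\lambda_s+r\tau_s\nu_0(y))}(y)\ \text{ on }[0.6,2].
\end{equation}
For $t\in(0,1]$, replace $\lambda$ by $\mathbf 1+t(\lambda-\mathbf 1)$ and $r$ by $r(t\eta(p))$ in \eqref{e:affine}. The affine maps involved have a common fixed point, because $\tau$ is proportional to $\lambda-\mathbf 1$. They therefore commute and satisfy the relation. They also satisfy \eqref{e:window} with $t\eta(p)$ in place of $\eta(x)$. We thus get actions on $[-\infty,2]$, flat at $2$, which converge to the trivial one as $t\to0$. This completes the path.

\begin{proof}[Proof of Proposition \ref{p:small}]
All the actions under consideration are supported in $[1/3,2/3]$. We may thus use a single diffeomorphism $I\to[0,1]$ to identify $\rho_0$ with $\rho$, and view $U$ as a neighborhood of the trivial action on $I$.

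Fix $n_0$. The number $\eta_{n_0}$ can be chosen uniformly for $\rho$ in a neighborhood of the trivial action. For $\rho$ in a smaller neighborhood $V$, all points of $[0,1]$ are then admissible. Define a map on $[0,1]$ by sending $p\in Z$ to $\rho_p$, and by following the path of Step 2 on the closure of each gap.

To see that this map is continuous, it suffices to check that the diameter of the path attached to a gap $(p,q)$ goes to $0$ with $q-p$. On such a gap, each $Ds$ takes the value $1$, so $\max_{[p,q]}\eta$ goes to $0$ with $q-p$. By \eqref{e:small} and the uniform continuity of \eqref{e:M} and \eqref{e:affine} in the parameters, the whole path is then close to $\rho_p$. We have thus joined $\rho_0$ to the trivial action $\rho_1$.

Finally, this path lies in $U$ if $n_0$ is large enough and $V$ is small enough. On $(-\infty,0.7]$, this follows from the choice of $\eps_n$ and from $r\le2^{-n_0}$. On $[0.6,3]$, it follows from the continuity of \eqref{e:M} and \eqref{e:affine}, since $M[\id;x,\delta,0]=\id$ for all $x$ and $\delta$.
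\end{proof}

\begin{proof}[Proof of Proposition \ref{p:end}]
Here $\eta(p)=0$, so all points close to $p$ are admissible. Follow the actions $\rho_t$, $t\in[0,p]$, and then the beginning of the path of Step 2, up to an action $\rho_{x,\xi}$ with $x>p$ so close to $p$ that $x+d<q$. This action equals $T_{r\tau^*}$ near $-\infty$, so it has a straight end there. It has no global fixed point in $(-\infty,0.7]$, and on $[0.6,3]$ it is the expression of $\rho$ in the coordinate $x+\chi_\delta$. Its global fixed points are therefore $-\infty$ and the points of $[\chi_\delta^{-1}(q-x),3]$, and $\chi_\delta^{-1}(q-x)<3$.
\end{proof}

\begin{rem}
The direction $v(x)/|v(x)|$ may oscillate wildly as $x$ approaches a flat fixed point. This is why the speed $r$ must go to $0$ there, and why the family $\cP$ must be compact. On the other hand, $r$ is allowed to go to $0$ as slowly as we wish, and for this reason no quantitative form of Herman's theorem is needed.
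\end{rem}

\subsection{Deformation of actions without global fixed point}\label{ss:line}

This section is devoted to the proof of Proposition \ref{p:line}. Nothing is close to a translation any more. The plan is to deform the second handle until one of its simple closed curves has no fixed point, while the first handle carries the errors away.

Let $\tau^\circ:=(e,1,\dots,1)$. Denote by $\cY$ the set of actions on $\R$ that equal $T_{\tau^\circ}$ near $\pm\infty$, except that near $-\infty$ the generator $b_1$ is only required to commute with $T$. We split the generators into two \emph{blocks}: the first handle, and the union of the other ones. The \emph{boundary} of a block is the product of its commutators.

\begin{lem}\label{l:follow}
Let $\rho\in\cY$. Suppose that one of the blocks has no common fixed point in $(-\infty,x_1]$. Let $K\subset(-\infty,x_1)$ be compact, and let $\gamma>0$ and $y_1\in\R$. There is $\eps>0$ with the following property.

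Consider a deformation of the other block along which its generators and its boundary are unchanged outside $K$, and its boundary moves by less than $\eps$ in the $C^0$ distance. This deformation can be turned into a path in $\cY$ starting at $\rho$, by a compactly supported modification of the former block of $C^0$ size less than $\gamma$, followed by a modification of $b_1$ on $(-\infty,y_1]$.
\end{lem}

\begin{proof}
Choose $x_0$ far to the left of $K$ and of $y_1$, in the region where $\rho$ has the form prescribed for $\cY$. Permute the relator cyclically so that the former block comes first. The defect is then supported in $K$ and $C^0$-small. Apply the Transport Lemma to this block, with $\Omega$ reduced to a point. The defect becomes the identity on $[x_0,\infty)$, and it remains small and compactly supported. The same holds for the original relator, since $[a_1,b_1]$ is the identity on $(-\infty,x_0]$ if the relator was permuted. The maps $a_1$, $b_1a_1b_1^{-1}$ and $c\,a_1$ are $C^0$-close to $T$ on $(-\infty,x_0]$, so we can solve for $b_1$.
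\end{proof}

\begin{proof}[Proof of Proposition \ref{p:line}]
We proceed in five steps. The paths of Steps 2 to 4 are not by translations near $-\infty$; this is repaired in Step 5.

\medskip
\noindent\underline{Step 1: normalization of the ends.} Near $-\infty$, the action is $T_\tau$ for some $\tau\ne0$. Using an element of $\cP$, we find a nowhere vanishing profile going from $\tau$ on the right to $\tau^\circ$ on the left. Replace the action, far to the left, by the one defined by this profile. The old and the new actions are joined by a path. Indeed, both profiles can be gradually multiplied by a cutoff function vanishing on a half-line that contains the set where they differ. Doing the same near $+\infty$, we may assume that $\rho$ equals $T_{\tau^\circ}$ near $\pm\infty$, and still has no global fixed point.

\medskip
\noindent\underline{Step 2: removing the common fixed points of each block.} Outside a compact interval $K_0$, both $a_1$ and $a_2$ move every point by at least $1/2$. There is $\ell>0$ such that each closed interval of length $2\ell$ meeting $K_0$ is free of fixed points for some generator. The changes made below will be so small that this remains true, and that $a_1$ and $a_2$ have no fixed point outside $K_0$.

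Suppose that neither block has a common fixed point in $(-\infty,x]$, where $x\in K_0$. Then one of them has none in $(-\infty,x+2\ell]$. Let $F$ be the set of common fixed points of the other one in $[x,x+\ell]$. Let $\beta$ be a bump function equal to $1$ near $F$, and replace each generator $s$ of this block by $s+t_s\beta$. Since a block has at least two generators, Sard's theorem gives arbitrarily small values of the $t_s$ for which no common fixed point is left in $(-\infty,x+\ell]$. As the whole block fixes $F$, its boundary is only modified near $F$, provided that the support of $\beta$ is close to $F$ and the $t_s$ are small. Lemma \ref{l:follow} turns this perturbation into a path in $\cY$, at the end of which neither block has a common fixed point in $(-\infty,x+\ell]$.

After finitely many such operations, \emph{the first handle has no common fixed point at all}. From now on, Lemma \ref{l:follow} allows us to realize by a path in $\cY$ any deformation of the second handle that is supported in a given compact set and changes its commutator by a sufficiently $C^0$-small amount. We do so in such a way that the first handle never acquires a common fixed point.

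\medskip
\noindent\underline{Step 3: finding an element without fixed point.} A \emph{basis} is a pair of words $(a,b)$ obtained from $(a_2,b_2)$ by substitutions $(a,b)\mapsto(b,ab^k)$, $k\in\Z$. These substitutions are invertible, and each of them inverts the commutator. We may therefore deform the second handle by deforming any basis. Each word in the second handle acts by one and the same translation near $+\infty$ and near $-\infty$.

Consider a basis $(a,b)$ for which this translation is nontrivial for $b$, and such that all the fixed points of $b$ are hyperbolic. After a small perturbation, this holds for $(a_2,b_2)$. The number of fixed points of $b$ is even. We show that, if it is positive, then it can be decreased by a deformation and a change of basis.

Let $y_1<\dots<y_{2n}$ be these points, and set $y_0:=-\infty$ and $y_{2n+1}:=+\infty$. Reversing the orientation of the line if necessary, we assume that $b>\id$ near $\pm\infty$. (This is harmless, as all deformations of $(a,b)$ will be compactly supported.) Let $C:=[a,b]$, so that $aba^{-1}=Cb$. There are two cases.

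\medskip
\noindent\emph{Case 1: one of the points $a^{\pm1}(y_2)$ lies outside $(y_1,y_3)$.} Let $k$ go to $+\infty$ or to $-\infty$. The points $y_i$ are alternately attracting and repelling for $b^k$. We claim that the fixed points of $ab^k$ stay bounded and can only accumulate on:
\begin{itemize}
\item the points $a(y_i)$, where $y_i$ is attracting and $a(y_i)\in(y_{i-1},y_{i+1})$;
\item the points $y_i$, where $y_i$ is repelling and $a^{-1}(y_i)\in(y_{i-1},y_{i+1})$.
\end{itemize}
Indeed, a fixed point $x_k$ satisfies $b^k(x_k)=a^{-1}(x_k)$. The boundedness follows from the fact that $a-\id$ is bounded. Passing to a subsequence, suppose that $x_k\to x$ and that all the $x_k$ lie in the closed interval bounded by two consecutive points $y_i$ and $y_j$, the first being repelling and the second attracting. Then $a^{-1}(x_k)$ lies in this interval too. If $x\ne y_i$, then $b^k(x_k)\to y_j$, so $x=a(y_j)$ is a point of the first type. If $x=y_i$, then $a^{-1}(y_i)$ lies in the interval. It is not $y_j$, since otherwise $a^{-1}(x_k)$ could lie in the interval only for $x_k=y_i$, giving $y_i=b^k(y_i)=y_j$. So $x$ is of the second type.

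By hypothesis, we can choose the sign of $k$ so that the index $i=2$ contributes no point. For large $|k|$, the fixed points of $w:=ab^k$ then lie in the interiors of at most $2n-1$ disjoint intervals, which can be taken as small as we like. Replace $w$ by $\kappa w$, where $\kappa$ is supported in these intervals, in such a way that each of them contains at most one fixed point, and a hyperbolic one. (It suffices to straighten the graph of $w$ over a small neighborhood of the convex hull of its fixed points in each interval.)

Letting $\kappa_t:=(1-t)\,\id+t\kappa$, this is achieved by the deformation $(\kappa_ta,b)$. The commutator of this pair is $\kappa_t(Cb)\kappa_t^{-1}b^{-1}$. It agrees with $C$ outside a fixed compact set, and it is arbitrarily $C^0$-close to $C$ when the intervals are small. So the deformation can be realized in $\cY$. In the resulting basis $(b,\kappa w)$, the second element is a nontrivial translation near $\pm\infty$, and it has fewer than $2n$ fixed points, all hyperbolic.

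\medskip
\noindent\emph{Case 2: both points $a^{\pm1}(y_2)$ lie in $(y_1,y_3)$.} The fixed points of $Cb$ are the points $y_i':=a(y_i)$. By hypothesis, $y_1<y_2'<y_3$ and $y_1'<y_2<y_3'$. We can thus choose
$$z\in(y_1,y_2)\cap(y_1',y_2')\qquad\text{and}\qquad \max(y_2,y_2')<y_*<\min(y_3,y_3').$$
Over $(-\infty,y_*]$, the graph of $b$ dips exactly once below each of the graphs of $\id$ and $C^{-1}$, namely over $(y_1,y_2)$ and $(y_1',y_2')$ respectively. We first remove both dips at once by a path of \emph{homeomorphisms} with constant commutator. The idea is to shape the dips into a single corner, and to slide it to a point where the two graphs meet.

Choose a small $\gamma>0$ such that $b^+:=\max\big(b,\gamma+\max(\id,C^{-1})\big)$ equals $b$ near $-\infty$ and near $y_*$. Choose a fixed point $x_*<z$ of $C$; it exists because $C$ is compactly supported. Join $P_0:=(z,b(z))$ to $P_1:=(x_*,x_*)$ by an arc in the half-plane $\{x\le z\}$ that stays strictly below both graphs, except at $P_1$.

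For a point $P$ of the plane, let $\Lambda_P$ be the homeomorphism whose graph consists of two rays issued from $P$, of slope $\eps$ on the left and $1/\eps$ on the right. We take $\eps$ so small that the derivatives of $b$, $\id$ and $C^{-1}$ lie in a compact subinterval of $(\eps,1/\eps)$, and that $\Lambda_P(y_*)>b(y_*)$ for all $P$ on the arc. In particular, $\Lambda_{P_0}\ge b$. Moreover, if $P$ lies strictly below the graph of $f\in\{\id,C^{-1}\}$, then $\Lambda_P$ dips exactly once below $f$.

We define a path $(b_t)_{t\in[0,1]}$, equal to $b$ on $[y_*,\infty)$, in two stages. On $(-\infty,y_*]$, we first take
$$\max\big(b,\min(\Lambda_P,b^+)\big),$$
where $P$ rises vertically to $P_0$ from far below. This joins $b$ to $\min(\Lambda_{P_0},b^+)$. We then take $\min(\Lambda_P,b^+)$, where $P$ follows the arc from $P_0$ to $P_1$.

The whole deformation is compactly supported. For $t<1$, each of $b_t$ and $Cb_t$ has exactly two fixed points in $(-\infty,y_*]$. They depend continuously on $t$, and the map is smaller than $\id$ between them and larger elsewhere. (In the first stage, the dip is the intersection of those of $b$ and $\Lambda_P$, both of which contain $z$.) At $t=1$, all four points merge into $x_*$.

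We next construct a path of homeomorphisms $a_t$, starting at $a$ and equal to $a$ near $\pm\infty$, such that $a_tb_ta_t^{-1}=Cb_t$.
\begin{itemize}
\item On $[y_3,\infty)$, we let $a_t:=a$.
\item Between the second fixed point of $b_t$ and $y_3$, we let $a_t:=(Cb_t)^{-j}a\,b_t^{\,j}$ for large $j$.
\item To the left of the first fixed point, we let $a_t:=(Cb_t)^{j}a\,b_t^{-j}$ for large $j$.
\item Between these two fixed points, for $t<1$, we choose a homeomorphism from a fundamental interval of $b_t$ to one of $Cb_t$, continuously in $t$ and equal to $a$ for $t=0$. We extend it by equivariance.
\end{itemize}
Each $a_t$ is a homeomorphism. At every $t$, the map $t\mapsto a_t(x)$ is continuous for all but finitely many $x$. By monotonicity, the path is thus continuous in the $C^0$ topology.

We now have $[a_t,b_t]=C$ for all $t$. Approximate this path uniformly by a path of pairs of smooth diffeomorphisms that starts at $(a,b)$ and is supported in a fixed compact set. At $t=1$, the graph of $b_t$ over $(-\infty,y_*]$ lies above the diagonal and touches it at a single point. We may thus require the final approximation of $b_t$ to be larger than $\id$ on $(-\infty,y_*]$ and equal to $b$ on $[y_*,\infty)$. If the approximation is good enough, the commutator stays as $C^0$-close to $C$ as we like, so the deformation can be realized in $\cY$. It removes the fixed points $y_1$ and $y_2$ and creates no new one.

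By induction, we reach an action in $\cY$ with a basis $(a,b)$ for which \emph{$b$ has no fixed point}.

\medskip
\noindent\underline{Step 4: straightening the action.} Assume that $b>\id$; otherwise, reverse the inequalities and the direction of the translations below. The relation reads $aba^{-1}=Cb$, where $C$ is now viewed as a word in the handles other than the second one. Let $T_\alpha$ and $T_\beta$ be the values of $a$ and $b$ near $+\infty$.

Consider the linear homotopy from these other handles to the translations prescribed by $\tau^\circ$. Along it, the word $C$ is compactly supported, so it moves points by less than some $u>0$. We perform three deformations in succession.
\begin{itemize}
\item We replace $b$ by $T_tb$, with $t$ going from $0$ to $u$.
\item We perform the linear homotopy above, at the end of which $C=\id$.
\item We deform $T_ub$ linearly to $T_\beta$.
\end{itemize}
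At all times, $b$ and $Cb$ are larger than $\id$, and they equal the same translation near $\pm\infty$. Lemma \ref{l:conj} therefore provides a unique $a$, equal to $T_\alpha$ near $+\infty$, such that $aba^{-1}=Cb$. This gives a path of actions ending at $T_{\tau^\circ}$. Near $-\infty$, the map $a$ commutes with the translation $b$, so its displacement is bounded along the path.

\medskip
\noindent\underline{Step 5: repairing the left end.} Concatenating Steps 2 to 4, we get a path $(\rho_t)_{t\in[0,1]}$ from the action of Step 1 to $T_{\tau^\circ}$, made of actions by translations near $+\infty$. Up to a translation, we may assume that the following holds on $(-\infty,0]$. For all $t$, we have $a_1=T$ and $c=\id$, and all generators move points by at most some $D\ge1$. For $t\in\{0,1\}$, the action is $T_{\tau^\circ}$.

Fix $n>12gD$. Let $X$ be a positive smooth function equal to $1$ on $[-1,\infty)$ and to $n$ near $-\infty$. Conjugate the first handle alone by the diffeomorphism that sends $\partial_y$ to $X\partial_y$ and is the identity on $[-1,\infty)$. This does not change $[a_1,b_1]$, which is supported in $[0,\infty)$, so we still have a path of actions. On some left half-line, we now have $a_1=T_n$, and $b_1$ commutes with it.

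Far inside this half-line, truncate the generators of the second block by Lemma \ref{l:trunc}. They become trivial near $-\infty$, and they move points of the half-line by at most $3D$. Hence, $c\,a_1>\id$ there. Extend the resulting path of tuples at both ends by linear homotopies, in which these truncations are replaced by the time-$1$ map of $\theta\,\partial_y$. Here, $\theta$ is a cutoff function going from $0$ on the left to $1$ on the right in the same region. The inequality $c\,a_1>\id$ persists.

Along the extended path, solve for $b_1$. Near $-\infty$, we get $(T_n,h_t,\id,\dots,\id)$, for a compact family of diffeomorphisms $h_t$ commuting with $T_n$. Absorb $h_t$, using the Absorption Lemma with $N$ large enough. We obtain a path of actions by translations near $\pm\infty$.

At its two ends, solving and absorbing have no effect, because the tuple was already an action and $h_t=T_{n\omega}$. These ends are therefore $\rho_0$ and $\rho_1$, with the constant profile $\tau^\circ$ replaced on the left by $(Xe,\theta,\dots,\theta)$. Deforming $X$ and $\theta$ linearly to $1$ joins them to $\rho_0$ and $\rho_1$ through actions by translations near $\pm\infty$. Finally, $\rho_1=T_{\tau^\circ}$ is joined to the trivial action by the path $T_{t\tau^\circ}$.
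\end{proof}

This completes the proofs of the Main Theorems \ref{t:A} and \ref{t:B}.

\section{Actions on the circle with a finite orbit}\label{s:circle}

\begin{proof}[Proof of Theorem C]
Identify the circle with $\R/n\Z$ in such a way that the finite orbit is the set of integer points. The action on this orbit is given by a surjective homomorphism $j:\Gamma\to\Z/n\Z$. An element $\gamma$ maps $[i,i+1]$ to $[i+j(\gamma),i+j(\gamma)+1]$ by a map that we view as an element $f(\gamma,i)$ of $\Diff^\infty_+([0,1])$. These maps form a cocycle:
$$f(\gamma\gamma',i)=f\big(\gamma,i+j(\gamma')\big)\circ f(\gamma',i).$$
Conversely, any such cocycle $f$ defines a smooth action on the circle through the maps $f(\gamma,i)^\flat$, and this action depends continuously on $f$. By Lemma \ref{l:flat}, our initial action is joined to the one defined in this way by its own cocycle.

Choose $\gamma_0$ with $j(\gamma_0)=1$. A cocycle is freely and continuously determined by the action $\gamma\mapsto f(\gamma,0)$ of $\ker j$ on $[0,1]$, together with the diffeomorphisms $f(\gamma_0^i,0)$ for $0<i<n$. Now $\ker j$ is the fundamental group of a closed orientable surface of genus at least two. By the Main Theorem \ref{t:A}, the space of cocycles is thus path-connected. The trivial cocycle gives an action by rotations. Since the actions of $\Gamma$ by rotations form a torus, this one is joined to the trivial action.
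\end{proof}

\begin{rem}
Where there is no finite orbit, the Transport Lemma still moves small defects freely around the circle. What is missing in order to answer Question 2 is a first place in which to absorb them. On the interval, such a place is created by magnifying the action near a global fixed point.
\end{rem}

\end{document}
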